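\documentclass[12pt]{amsart}

\usepackage{mathrsfs,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{con}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Car}{{\mathcal C}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Sq}{{\mathcal S}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\la}{\lambda}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title[Quantitative estimates for the Carleson operator]
{Quantitative estimates for the Carleson operator and Fourier series in $L\log L$}
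\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Carleson operator satisfies $\int(\Car f)g\le C\int Mf\,Mg$. It follows that its $L^p$ norm has the exact order $(p-1)^{-1}$ as $p\to1$, that the maximal Fourier partial sum maps $L\log L$ into $L^1$, and that the Fourier series of every function in $L\log L$ converges almost everywhere. We also lower the exponent in the $A_2$ bound for $\Car$ from $2$ to $3/2$.
\end{abstract}

\maketitle

\section{Introduction}
For $1<p<\infty$, the class $A_p$ consists of the weights $w$ on $\R$ for which
$$[w]_{A_p}=\sup_I\,\av{w}_I\av{w^{1-p'}}_I^{p-1}$$
is finite. Here $I$ runs over all intervals, and $\av{\cdot}_I$ denotes the average over~$I$.

The $L^p(w)$ norm of a Calder\'on--Zygmund operator is at most a multiple of $[w]_{A_p}^{\max(1,\frac1{p-1})}$, see \cite{H2}. Operators that are singular at many frequencies can behave worse. For the lacunary Littlewood--Paley square function, A.~Lerner \cite{L} found the sharp exponent $\frac32\frac1{p-1}$ for $1<p\le2$. It matches J.~Bourgain's theorem \cite{B} that the unweighted $L^p$ norm grows like $(p-1)^{-3/2}$. In general, a weighted bound controls the growth of the unweighted norms \cite{LPR}, so the two questions have to be studied together.

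We consider both questions for the Carleson operator
$$\Car f(x)=\sup_{a<b}|S_{[a,b]}f(x)|,\qquad \widehat{S_{[a,b]}f}=\widehat f\chi_{[a,b]}.$$
As a convolution, $S_{[a,b]}f$ is defined whenever $f(x)/(1+|x|)$ is integrable, and this is assumed throughout. The periodic counterpart is $S^*f=\sup_n|S_nf|$, where $S_nf$ are the partial sums of the Fourier series of $f\in L^1({\mathbb T})$.

By the theorems of L.~Carleson \cite{C} and R.~Hunt \cite{Hu}, $\Car$ is bounded on $L^p$ for $1<p<\infty$. The estimates of Hunt and P.~Sj\"olin \cite{Hu,Sj} give $\|\Car\|_{L^p\to L^p}\le C(p-1)^{-2}$ for $p\le2$, and $S^*:L\log^2L\to L^1$. Boundedness on $L^p(w)$, $w\in A_p$, is due to Hunt and W.-S.~Young \cite{HY}. The exponent $\max(p',\frac2{p-1})$ was obtained by F.~Di Plinio and Lerner \cite{DL} and by Di Plinio and A.~Fragkos \cite{DF}.

Near $L^1$, almost everywhere convergence was proved by Sj\"olin \cite{Sj} in $L\log L\log\log L$ and by N.~Antonov \cite{A} in $L\log L\log\log\log L$; see also \cite{AR}. S.~Konyagin \cite{K} showed that it fails in the class $\Phi(L)$ if $\Phi(t)=o(t\sqrt{\log t/\log\log t})$. A long-standing conjecture asserts convergence in $L\log L$, and its strong form asserts that $S^*:L\log L\to L^1$. For lacunary partial sums the strong form was proved by V.~Lie \cite{Li}. These are the closest earlier results known to us.

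Let $M$ be the Hardy--Littlewood maximal operator. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $f$ and all locally integrable $g\ge0$,
\begin{equation}\label{bil}
\int_{\R}(\Car f)\,g\le C\int_{\R}Mf\,Mg.
\end{equation}
In particular,
$$\|\Car\|_{L^p\to L^p}\simeq\max(p,p')\quad(1<p<\infty).$$
\end{theorem}

\begin{cor}\label{llogl}
If $f\in L\log L({\mathbb T})$, then
$$\|S^*f\|_{L^1({\mathbb T})}\le C\|f\|_{L\log L({\mathbb T})},$$
and $S_nf\to f$ almost everywhere.
\end{cor}

\begin{theorem}\label{wt}
For all $1<p<\infty$ and $w\in A_p$,
$$\|\Car\|_{L^p(w)\to L^p(w)}\le C_p[w]_{A_p}^{\frac32\max\big(1,\frac1{p-1}\big)}.$$
\end{theorem}

The lower bound in Theorem \ref{main} is immediate, since $2\Car f$ dominates the Hilbert transform $Hf$. The $L^1$ estimate in Corollary \ref{llogl} is also optimal. Indeed, $S^*f$ dominates the Fej\'er means, so for $f\ge0$ the condition $S^*f\in L^1$ forces $Mf\in L^1({\mathbb T})$, and then $f\in L\log L$ by \cite{St}. Theorem \ref{wt} improves the exponent of \cite{DL,DF} for $1<p<3$. We do not claim that it is sharp.

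The main new idea is a factorization. Suppose that, on an interval $Q$, the function $f$ is supported in a set $E$. Take $G$ with $|G|\ge1$ on $E$ whose Fourier coefficients have nearly the least possible $\ell^{5/4}$ norm; this defines a capacity of $E$. Write $f=G\f$ and pass to smaller and smaller intervals. As long as no part of $E$ has a much smaller capacity for its mass, duality bounds the local Fourier coefficients of $\f$ in $\ell^5$. On these scales $\Car f$ is controlled by an $\ell^5$ sum of Carleson operators applied to frequency pieces of $\f$, and the bound does not depend on how singular $f$ is. When the capacity drops, we choose a new $G$. Since the capacity of a set is never less than its measure, the average number of such changes is bounded by the $L\log L$ norm of $f$.

Several other ideas are borrowed. We work with S.~Petermichl's dyadic model of $H$ \cite{P,H1}. The selection and the change of frequencies in Lemma~\ref{chain} go back to \cite{C,Hu}. Lemma \ref{ck} uses the decomposition of M.~Christ and A.~Kiselev \cite{CK}. The exhaustion in Lemma \ref{step} is of the kind used in Nikishin's factorization theorem, and the iteration resembles the density increment arguments of additive combinatorics. In Theorem \ref{wt} the factor $[w]_{A_2}^{1/2}$ comes from the Chang--Wilson--Wolff inequality \cite{CWW}, as in \cite{B,L}. It is applied to many operators at once, as in \cite{GHS}.

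Section 2 collects notation and known facts. Section 3 contains the time-frequency estimates. The decomposition of $f$ is constructed in Section~4, and the theorems are proved in Section 5. Some open questions are discussed in Section 6.

\section{Preliminaries}
The letters $c,C$ denote positive constants, absolute unless a dependence is indicated. We write $e_\xi(x)=e^{2\pi i\xi x}$.

\subsection{Trees and the dyadic model}
A \emph{tree} with \emph{top} $R$ is a finite family $\T$ of dyadic subintervals of an interval $R$ which contains $R$ and contains the parent of each of its other members. Let $\T^*$ be the family of all children of members of $\T$. The intervals of $\T^*\setminus\T$ are the \emph{leaves} of $\T$. They partition $R$, and every interval of $\T\cup\T^*$ is a union of leaves.

To split $\T$ by \emph{stopping} at a condition means the following. We take as new tops the maximal intervals of $\T$ strictly inside the current top that satisfy the condition, and we repeat this for each new top. The result is a partition of $\T$ into trees.

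Let $I_-,I_+$ be the halves of $I$. Put $r_I=\chi_{I_+}-\chi_{I_-}$ and $\psi_I=r_{I_-}-r_{I_+}$, so that $|\psi_I|=\chi_I$. Set
$$m_I(f,\xi)=\av{fe_{-\xi}}_I,\qquad d_I(f,\xi)=\frac{m_{I_+}(f,\xi)-m_{I_-}(f,\xi)}2.$$
For a finite sequence $z$ let
$$\|z\|_*=\max_{a\le b}|z_a+\dots+z_b|+\|z\|_{\ell^2}.$$
This is a norm, and $\|z\|_*\le2\|z\|_{\ell^1}$.

A \emph{system} on $\T$ is a family ${\bf f}=(f_I)_{I\in\T}$ with $f_I\in L^2(I)$. A single function is identified with the system of its restrictions. Define
$$V_\T{\bf f}(x)=\sup_{\xi\in\R}\big\|\big(d_I(f_I,\xi)\psi_I(x)\big)_{x\in I\in\T}\big\|_*,$$
where the intervals are listed by decreasing length, and
$$\Sq_\T f(x)=\sup_{\xi\in\R}\Big(\sum_{I\in\T}|d_I(f,\xi)|^2\chi_I(x)\Big)^{1/2}.$$
Both operators are sublinear and do not increase when $\T$ is replaced by a subtree. If $\T$ is partitioned into trees $\T'$, then $V_\T\le\sum V_{\T'}$ and $\Sq_\T^2\le\sum\Sq_{\T'}^2$. The function $\Sq_\T f$ is constant on each leaf, and $V_\T{\bf f}$ is constant on each half of a leaf.

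\begin{lemma}\label{red}
For every weight $v$, every $1\le r<\infty$ and every $f\in L^2$,
$$\|\Car f\|_{L^r(v)}\le C\sup_\T\|V_\T f\|_{L^r(v)}.$$
\end{lemma}

\begin{proof}
We have $S_{[a,b]}f=\frac i2\big(e_aH(e_{-a}f)-e_bH(e_{-b}f)\big)$, and $S_{[a,b]}f(x)$ is continuous in $a,b$. So it suffices to estimate $\max_{\xi\in\Xi}|H(e_{-\xi}f)|$ for finite sets $\Xi\subset{\mathbb Q}$. By \cite{P,H1}, there are a constant $c_0$ and a probability measure on translated and dilated dyadic grids ${\mathscr D}$ such that, for $h\in L^2$,
$$Hh=c_0\,{\mathbb E}\sum_{I\in{\mathscr D}}d_I(h,0)\psi_I\quad\text{a.e.}$$
Each series converges unconditionally in $L^2$, and each finite part of a grid lies in a union of at most two disjoint trees. It remains to apply Minkowski's inequality and Fatou's lemma.
\end{proof}

The next lemma is a standard summation over level sets.

\begin{lemma}\label{sum}
Let ${\bf f}$ be a system on $\T$, let $v$ be a weight and $1\le r<\infty$. Let $g\ge0$ satisfy $0<\inf_Ig<\infty$ for $I\in\T$. Suppose that
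$$\|V_{\T'}{\bf f}\|_{L^{2r}(v)}\le A\la\,v(R')^{1/(2r)}$$
whenever $\T'\subset\T$ is a tree with top $R'$ and $\inf_Ig\le\la$ for all $I\in\T'$. Then $\|V_\T{\bf f}\|_{L^r(v)}\le C_rA\|g\|_{L^r(v)}$.
\end{lemma}

\begin{proof}
The intervals $I\in\T$ with $2^{k-1}<\inf_Ig\le2^k$ form trees whose tops are disjoint and lie in $\{g>2^{k-1}\}$. Let $Z_k$ be the sum of $V_{\T'}{\bf f}$ over these trees. Then
$$V_\T{\bf f}\le\sum_kZ_k\le Cg^{1/2}\sup_k2^{-k/2}Z_k$$
and
$$\sum_k2^{-kr}\int Z_k^{2r}v\le A^{2r}\sum_k2^{kr}v(\{g>2^{k-1}\})\le C_rA^{2r}\int g^rv.$$
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Exponential estimates}
Let $(b_I)$ be a finitely supported family of complex numbers indexed by the dyadic subintervals of $J$. Put $Y(x)=\|(b_I\psi_I(x))_{I\ni x}\|_*$. The sum $\sum b_I\psi_I$ is a Haar series with square function $(\sum|b_I|^2\chi_I)^{1/2}$. By the John--Nirenberg inequality and Doob's inequality,
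\begin{equation}\label{jn}
\sup_{J'}\frac1{|J'|}\sum_{I\subset J'}|b_I|^2|I|\le A^2\quad\Longrightarrow\quad\av{e^{cY/A}}_J\le C,
\end{equation}
where $J'$ runs over the dyadic subintervals of $J$. By the Chang--Wilson--Wolff inequality \cite{CWW},
\begin{equation}\label{cww}
\sum_I|b_I|^2\chi_I\le1\quad\Longrightarrow\quad\av{e^{cY^2}}_J\le C.
\end{equation}

\subsection{Weights and extrapolation}
We use S.~Buckley's bound $\|M\|_{L^2(w)\to L^2(w)}\le C[w]_{A_2}$ \cite{Bu} and E.~Stein's inequality \cite{St}
\begin{equation}\label{stein}
\int_I|f|\log\Big(e+\frac{|f|}{\av{|f|}_I}\Big)\le C\int_IMf.
\end{equation}
Let $N=[w]_{A_2}$. The sharp reverse H\"older inequality (see \cite{HPR}) gives
\begin{equation}\label{open}
[w]_{A_p}\le CN\quad(p\ge2-c/N),
\end{equation}
and also $w(E)\le C(|E|/|I|)^{c/N}w(I)$ for $E\subset I$. Hence, for $X\ge0$,
\begin{equation}\label{ainf}
\av{e^X}_I\le C\quad\Longrightarrow\quad\int_IX^4w\le C'N^4w(I).
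\end{equation}
The following extrapolation theorem can be found in \cite{D}.

\begin{theorem}\label{ext}
Let $\alpha>0$. If $\|h\|_{L^2(w)}\le[w]_{A_2}^\alpha\|f\|_{L^2(w)}$ for all $w\in A_2$, then, for $1<p<\infty$ and $w\in A_p$,
$$\|h\|_{L^p(w)}\le C_{p,\alpha}[w]_{A_p}^{\alpha\max\big(1,\frac1{p-1}\big)}\|f\|_{L^p(w)},$$
with $C_{p,\alpha}$ locally bounded in $p$.
\end{theorem}

\subsection{Local Fourier norms and a capacity}
For $1<r<\infty$ and $\f\in L^2(I)$, let
$$\|\f\|_{r,I}=\Big(\sum_{n\in\Z}|m_I(\f,n/|I|)|^r\Big)^{1/r}$$
be the $\ell^r$ norm of the Fourier coefficients of $\f$ on $I$. By the Plancherel--P\'olya theorem (see \cite{Le}),
\begin{equation}\label{pp}
\|\f\|_{r,I}\simeq_r|I|^{-1/r'}\|\widehat{\f\chi_I}\|_{L^r(\R)},\qquad\sup_\xi|m_I(\f,\xi)|\le C_r\|\f\|_{r,I}.
\end{equation}
By M.~Riesz's theorem, for every interval $J$,
\begin{equation}\label{riesz}
\|\widehat{h\chi_J}\|_{L^r}\le C_r\|\widehat h\|_{L^r}.
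\end{equation}
In particular, $\|\f\|_{r,I_\pm}\le C_r\|\f\|_{r,I}$.

We call the sets $[a2^k,(a+1)2^k)\cap\Z$, $a\in\Z$, the \emph{$k$-blocks}. The dyadic subintervals of $Q$ of length $2^{-k}|Q|$ form \emph{generation} $k$.

\begin{lemma}\label{scale}
Let $G=\sum_nc_ne_{n/|Q|}$ with $c\in\ell^{5/4}$, let $k\ge0$, and let $c^{(a)}$ be the restriction of $c$ to the $a$-th $k$-block. Then, for $s=4$ and $s=\infty$,
$$\Big(2^{-k}\sum_I\|G\|_{5/4,I}^s\Big)^{1/s}\le C\Big(\sum_a\|c^{(a)}\|_{\ell^{s'}}^{5/4}\Big)^{4/5},$$
where $I$ runs over generation $k$. For $s=\infty$ the left-hand side is a maximum.
\end{lemma}

\begin{proof}
We may assume that $Q=[0,1)$ and that $c$ is finitely supported. Write $x=2^{-k}(j+u)$ with $0\le u<1$, and $n=a2^k+b$ with $0\le b<2^k$. Expanding $e^{2\pi ibu/2^k}$ in powers of $u$ gives
$$G(x)=\sum_{l\ge0}\frac{(2\pi iu)^l}{l!}\sum_ag_{a,l}(j)e^{2\pi iau},$$
where
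$$g_{a,l}(j)=\sum_bc_{a2^k+b}\,(b/2^k)^le^{2\pi ibj/2^k}.$$
Multiplication by $u$ is bounded in the norm $\|\cdot\|_{5/4,[0,1)}$, because the discrete Hilbert transform is bounded on $\ell^{5/4}$. So, on the $j$-th interval $I$,
$$\|G\|_{5/4,I}\le\sum_l\frac{C^l}{l!}\Big(\sum_a|g_{a,l}(j)|^{5/4}\Big)^{4/5}.$$
By the Hausdorff--Young inequality on $\Z/2^k\Z$, the normalized $\ell^s$ norm of $g_{a,l}$ is at most $\|c^{(a)}\|_{\ell^{s'}}$. Now apply Minkowski's inequality.
\end{proof}

\begin{definition}
For a measurable set $E\subset Q$, put
$$\cp_Q(E)=\inf\big\{|Q|\,\|G\|_{5/4,Q}^4:\ |G|\ge1\ \text{a.e. on }E\big\}.$$
\end{definition}

The capacity is monotone in $E$. The Hausdorff--Young inequality gives $\av{|G|^4}_Q\le\|G\|_{4/3,Q}^4\le\|G\|_{5/4,Q}^4$, and $G=1$ is admissible. Therefore
\begin{equation}\label{cap}
|E|\le\cp_Q(E)\le|Q|.
\end{equation}

\section{Layered systems}
We need estimates for systems in which the function changes from time to time as one moves down the tree.

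\begin{definition}
Let $n\ge1$. A system ${\bf f}$ on $\T$ is \emph{$n$-layered} if $\T$ is partitioned into trees $\LL$ (the \emph{layers}) with tops $R_\LL$ such that
$$|J|+\sum_{\LL:R_\LL\subsetneq J}|R_\LL|\le n|J|\quad(J\in\T),$$
and for each $\LL$ the functions $f_I$, $I\in\LL$, are restrictions of one function $f^\LL$.
\end{definition}

The restriction of an $n$-layered system to a subtree $\T'$ with top $R'$ is $n$-layered. Its layers are the non-empty families $\LL\cap\T'$, and their tops have total length at most $n|R'|$.

\begin{lemma}\label{chain}
Let ${\bf f}$ be an $n$-layered system on a tree $\T$ with top $R$. Let $B\ge1$ and $N\ge\log(enB)$. Assume that for every layer $\LL$ and every $0<\beta<1$ there is a function $h$ with $\av{|h|^2}_{R_\LL}\le B\beta^{-6}$ such that
$$|m_K(f^\LL,\xi)|\le1,\qquad|m_K(f^\LL-h,\xi)|\le\beta\qquad(K\in\LL^*,\ \xi\in\R).$$
Then there is a function $X\ge0$ on $R$ with $\av{e^X}_R\le C$ such that
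\begin{enumerate}
\item $V_\T{\bf f}\le C\sqrt n\,(N+X)$;
\item if $n=1$, ${\bf f}=f$ and $\Sq_\T f\le1$, then $V_\T f\le C(N+X)/\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $I\in\T$ write $d_I(\xi)=d_I(f_I,\xi)$ and $a_I(\xi)=\max_\pm|m_{I_\pm}(f_I,\xi)|$. Thus $|d_I|\le a_I\le1$.

\emph{Step 1: selection of frequencies.} Fix $j\ge1$ and a layer $\LL$, and take the function $h$ corresponding to $\beta=2^{-j-2}$. Start with $\rho=h$, and go through the intervals $K\in\LL^*$ in order of decreasing length. As long as there is $\eta$ with $|m_K(\rho,\eta)|>\beta$, subtract $\beta\theta e_\eta\chi_K$ from $\rho$, where $\theta=m_K(\rho,\eta)/|m_K(\rho,\eta)|$, and record the pair $(J,\eta)$, where $J$ is the parent of $K$. Each subtraction lowers $\|\rho\|_{L^2}^2$ by at least $\beta^2|K|$, so the process ends.

Let ${\mathcal P}_j$ be the list of the pairs recorded in all layers, with repetitions, and let $\nu_j=\sum_{(J,\eta)\in{\mathcal P}_j}\chi_J$. Then
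\begin{equation}\label{count}
\int\nu_j\le2nB\beta^{-8}|R|\le Ce^N2^{8j}|R|.
\end{equation}
We claim that if $x\in I\in\T$ and $a_I(\xi)>2^{-j}$, then some $(J,\eta)\in{\mathcal P}_j$ satisfies
\begin{equation}\label{near}
J\supset I\quad\text{and}\quad|\xi-\eta|\,|I|\le\nu_j(x).
\end{equation}
Indeed, let $K$ be a child of $I$ with $|m_K(f_I,\xi)|>4\beta$. Consider the process in the layer of $I$ at the moment when it leaves $K$. Then $|m_K(h-\rho,\xi)|>2\beta$. On $K$, the function $h-\rho$ is a sum of at most $\nu_j(x)$ terms $\beta\theta e_\eta$, each recorded with some $J\supset I$. Since $|m_K(e_\eta,\xi)|\le(\pi|K||\xi-\eta|)^{-1}$, the claim follows.

\emph{Step 2: one frequency.} For all $\eta\in\R$ and $J'\in\T$,
\begin{equation}\label{carl}
\sum_{I\in\T:\,I\subset J',\ a_I(\eta)\le2^{2-j}}|d_I(\eta)|^2|I|\le Cn2^{-j}|J'|.
\end{equation}
To see this, let $\Phi(z)=(4^{-j}+|z|^2)^{1/2}$. This function is convex on ${\mathbb C}$, and its Hessian is at least $c2^j$ times the identity on the disc $|z|\le2^{2-j}$. Hence
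$$\sum_\pm|I_\pm|\Phi\big(m_{I_\pm}(f_I,\eta)\big)-|I|\Phi\big(m_I(f_I,\eta)\big)$$
is non-negative, and it is at least $c2^j|d_I(\eta)|^2|I|$ when $a_I(\eta)\le2^{2-j}$. On each layer of the subtree $\{I\in\T:I\subset J'\}$ these quantities telescope to at most twice the length of the top. This proves (\ref{carl}).

For $(J,\eta)\in{\mathcal P}_j$ let $Z_{J,\eta}(x)$ be the norm $\|\cdot\|_*$ of the sequence $d_I(\eta)\psi_I(x)$, where $I\in\T$ and $x\in I\subset J$. Define $Y_{j,J,\eta}(x)$ in the same way, after replacing by zero the terms with $a_I(\eta)>2^{2-j}$. Set
$$e^X=1+e^{-N}\sum_{j\ge1}2^{-9j}\sum_{(J,\eta)\in{\mathcal P}_j}\chi_J\exp\big(c2^{j/2}n^{-1/2}Y_{j,J,\eta}\big).$$
In case (ii), add $\chi_J\exp(cZ_{J,\eta}^2)$ to each term of the inner sum. By (\ref{jn}), (\ref{cww}), (\ref{count}) and (\ref{carl}), $\av{e^X}_R\le C$. Put $X_j=N+j+X$. Then, for $(J,\eta)\in{\mathcal P}_j$, we have on $J$
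\begin{equation}\label{xb}
\log\nu_j\le CX_j,\qquad Y_{j,J,\eta}\le C\sqrt n\,2^{-j/2}X_j,
\end{equation}
and in case (ii) also $Z_{J,\eta}\le C\sqrt{X_j}$.

\emph{Step 3: an arbitrary frequency.} Fix $x\in R$ and $\xi\in\R$. Let $I_0\supset I_1\supset\dots$ be the intervals of $\T$ containing $x$, and put
$$z_k(\zeta)=e_\zeta(x)d_{I_k}(\zeta)\psi_{I_k}(x).$$
We have to estimate $\|z(\xi)\|_*$. For $j\ge0$ let $k_j$ be the first $k$ with $a_{I_k}(\xi)>2^{-j}$, and let $k_j=\infty$ if there is none. Then $\infty=k_0\ge k_1\ge\dots$. Every $k$ with $z_k(\xi)\ne0$ belongs to one of the ranges $[k_j,k_{j-1})$, and on this range $a_{I_k}(\xi)\le2^{1-j}$.

Suppose that $k_j<\infty$, and take $(J,\eta)$ from (\ref{near}) with $I=I_{k_j}$. If $K$ is a child of $I_k$, the function $\zeta\mapsto e_\zeta(x)m_K(f_{I_k},\zeta)$ has exponential type at most $2\pi|I_k|$ and is bounded by $1$ on $\R$. By Bernstein's inequality, its derivative is bounded by $2\pi|I_k|$. Let
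$$t=j+\lceil\log_2(2\pi\nu_j(x))\rceil\le CX_j(x).$$
It follows that, for all $k\ge k_j+t$,
\begin{equation}\label{chg}
\max\big(|z_k(\xi)-z_k(\eta)|,\,|a_{I_k}(\xi)-a_{I_k}(\eta)|\big)\le2^{-j}2^{k_j+t-k}.
\end{equation}
In particular, $a_{I_k}(\eta)\le2^{2-j}$ for $k_j+t\le k<k_{j-1}$. We estimate the first $t$ terms trivially and the others by (\ref{chg}). The part of $z(\xi)$ in the range $[k_j,k_{j-1})$ then has norm at most
\begin{equation}\label{rng}
4t2^{-j}+Y_{j,J,\eta}(x)+4\cdot2^{-j}\le C\sqrt n\,2^{-j/2}X_j(x).
\end{equation}
Summing over $j$ gives (i).

For (ii), let $j_0$ be the least positive integer with $2^{j_0}\ge N$. By (\ref{rng}), the ranges with $j>j_0$ contribute at most $C(N+X(x))/\sqrt N$. The remaining range is $[k_{j_0},\infty)$. If it is non-empty, use $t$ and $(J,\eta)$ corresponding to $j_0$. Since $\|z(\xi)\|_{\ell^2}\le1$, the first $t$ terms have norm at most $2\sqrt t$. By (\ref{chg}), the other terms have norm at most $Z_{J,\eta}(x)+4$. The total is at most $C\sqrt{N+X(x)}\le C(N+X(x))/\sqrt N$.
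\end{proof}

The next lemma is a form of the Carleson--Hunt theorem in which the $L^5$ norm is replaced by local Fourier norms.

\begin{lemma}\label{five}
For every $n$-layered system ${\boldsymbol\f}$ on $\T$,
$$\|V_\T{\boldsymbol\f}\|_{L^5}\le C\sqrt n\log(en)\Big(\sum_\LL\ \sum_{J\text{ leaf of }\LL}|J|\,\|\f^\LL\|_{5,J}^5\Big)^{1/5}.$$
\end{lemma}

\begin{proof}
Let $a=\max_{\LL,J}\|\f^\LL\|_{5,J}\chi_J$, with the maximum over the pairs in the sum, and let $g=(M(a^2))^{1/2}$. We may assume that $a\not\equiv0$. Since $\|g\|_{L^5}\le C\|a\|_{L^5}$, it suffices to check the hypothesis of Lemma \ref{sum} with $r=5$, $v=1$ and $A=C\sqrt n\log(en)$.

Let $\T'$ and $\la$ be as in that lemma. Then $\av{a^2}_I\le\la^2$ for $I\in\T'$. Fix a layer $\LL$ and $0<\beta<1$. On each leaf $J$ of $\LL$, define $h$ as the sum of those terms of the Fourier series of $\f^\LL$ on $J$ whose coefficients exceed $\beta^2\|\f^\LL\|_{5,J}$ in modulus. Then
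$$\av{|h|^2}_J\le\beta^{-6}\|\f^\LL\|_{5,J}^2,\qquad\|\f^\LL-h\|_{10,J}\le\beta\|\f^\LL\|_{5,J}.$$
Let $I\in\LL\cap\T'$, and let $K$ be a child of $I$. Both are unions of leaves of $\LL$. Hence $\av{|h|^2}_I\le\beta^{-6}\la^2$ and, by (\ref{pp}),
$$|m_K(\f^\LL,\xi)|\le C\av a_K\le C\la,\qquad|m_K(\f^\LL-h,\xi)|\le C\beta\la.$$
So Lemma \ref{chain}(i) applies to ${\boldsymbol\f}/(C\la)$ on $\T'$, with $B=1$ and $N=\log(en)$. It gives the required $L^{10}$ bound.
\end{proof}

\begin{lemma}\label{prod}
Let $\T$ be a tree with top $R\subset Q$, all of whose members have length at least $\ell$. Let $G=\sum_\eta c_\eta e_\eta$ be a Fourier series on $Q$ with at most $L$ non-zero terms in each of the frequency intervals $[a/\ell,(a+1)/\ell)$, $a\in\Z$. If ${\boldsymbol\f}$ is an $n$-layered system on $\T$ with $\|\f_I\|_{5,I}\le1$ for all $I\in\T$, then
$$\|V_\T(G{\boldsymbol\f})\|_{L^5}\le C_Ln^{7/10}\log(en)\|G\|_{5/4,Q}|R|^{1/5}.$$
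\end{lemma}

\begin{proof}
Let $W(x,\zeta)=\|(d_I(\f_I,\zeta)\psi_I(x))_{x\in I\in\T}\|_*$. Put $\delta=\ell/2$ and
$$W_a(x)=\sup_{|\delta\zeta-a|\le1/2}W(x,\zeta)\quad(a\in\Z).$$
We have $d_I(G\f_I,\xi)=\sum_\eta c_\eta d_I(\f_I,\xi-\eta)$. For fixed $\xi$ and $a$, at most $3L$ of the points $\zeta=\xi-\eta$ with $c_\eta\ne0$ satisfy $|\delta\zeta-a|\le1/2$. By H\"older's inequality,
\begin{equation}\label{hold}
V_\T(G{\boldsymbol\f})\le\|G\|_{5/4,Q}\Big(3L\sum_aW_a^5\Big)^{1/5}.
\end{equation}

Let $k_a=\delta^{-1}e_{a/\delta}\chi_{[0,\delta]}$. Then $|\widehat k_a(\zeta)|\ge2/\pi$ for $|\delta\zeta-a|\le1/2$, and $\sum_a|\widehat k_a|^5\le\sum_a|\widehat k_a|^2=1$. Let $J$ be a leaf of a layer $\LL$. Since $|J|\ge\delta$, we can write
$$(\f^\LL\chi_J)*k_a=u+v(\cdot-\delta),$$
where $u$ is the restriction of the left-hand side to $J$, and $v$ is also supported in~$J$. Let $u_a^\LL$ and $v_a^\LL$ be the sums of these functions over the leaves of $\LL$. They define $n$-layered systems ${\bf u}_a$ and ${\bf v}_a$. Every $K\in\LL^*$ is a union of leaves, so
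$$\widehat k_a(\zeta)\,m_K(\f^\LL,\zeta)=m_K(u_a^\LL,\zeta)+e^{-2\pi i\delta\zeta}m_K(v_a^\LL,\zeta).$$
Therefore $W_a\le\frac\pi2(V_\T{\bf u}_a+V_\T{\bf v}_a)$. By (\ref{pp}) and (\ref{riesz}), for every leaf $J$ of $\LL$,
$$\sum_a\big(\|u_a^\LL\|_{5,J}^5+\|v_a^\LL\|_{5,J}^5\big)\le C\|\f^\LL\|_{5,J}^5\le C,$$
because the parent of $J$ belongs to $\LL$. The leaves of all layers have total length at most $n|R|$. Thus Lemma \ref{five} yields
$$\sum_a\int W_a^5\le C\big(\sqrt n\log(en)\big)^5n|R|,$$
and we conclude by (\ref{hold}).
\end{proof}

\section{Two key lemmas}
In this section $f$ is a fixed bounded function and $d\mu=|f|\,dx$. Sets of $\mu$-measure zero do not affect the coefficients $d_I(f\chi_E,\xi)$, and we discard them without comment. A family of sets $(E_I)_{I\in\T}$ is \emph{decreasing} if $E_I\subset I$, and $E_{I'}\subset E_I$ whenever $I'\subset I$.

\begin{lemma}\label{ck}
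Let $\T,R,Q,G,L$ be as in Lemma \ref{prod}, with $\|G\|_{5/4,Q}\le\gamma$, and let $\la>0$. Let $(E_I)_{I\in\T}$ be a decreasing family such that $|G|\ge1/2$ on $E_R$. Assume that, for all $I\in\T$ and all measurable $F\subset E_I$,
\begin{equation}\label{sat}
\mu(E_I)\le\la|I|,\qquad\mu(F)\le\la\gamma^{-4}\cp_I(F).
\end{equation}
Then the system ${\bf f}=(f\chi_{E_I})_{I\in\T}$ satisfies $\|V_\T{\bf f}\|_{L^5}\le C_L\la|R|^{1/5}$.
\end{lemma}

\begin{proof}
Let $F\subset E_I$ and $\mu(F)\le\beta\la|I|$. If $\|P\|_{5/4,I}\le1$, then the set $\{y\in F:|P(y)|>t\}$ has capacity at most $t^{-4}|I|$. By (\ref{sat}),
$$\frac1{|I|}\int_F|P|\,d\mu\le\la\int_0^\infty\min\big(\beta,(\gamma t)^{-4}\big)\,dt=\frac43\beta^{3/4}\frac\la\gamma.$$
By Parseval's identity and the duality of $\ell^{5/4}$ and $\ell^5$, we obtain
\begin{equation}\label{dual}
\|f\chi_F/G\|_{5,I}\le3\beta^{3/4}\la/\gamma.
\end{equation}

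We now split ${\bf f}$ into layered systems. For $y\in E_R$ let $J(y)$ be the smallest $I\in\T$ with $y\in E_I$. Put
$$h_I=\frac{\mu(\{y:J(y)=I\})}{\la|I|},\qquad\tau(I)=\sum_{I'\supsetneq I}h_{I'},\qquad\tau(y)=\sum_{I'\supset J(y)}h_{I'},$$
where all intervals belong to $\T$. By (\ref{sat}),
\begin{equation}\label{haz}
\sum_{I\subset J}h_I|I|=\mu(E_J)/\la\le|J|\quad(J\in\T).
\end{equation}
Since $h_{J(y)}>0$ for $\mu$-almost every $y$, we have
$$E_I=\{y\in E_R\cap I:\tau(y)>\tau(I)\}.$$
For $j\ge0$, let $E_I^j$ be the set of $y\in E_R\cap I$ for which $j$ is the least non-negative integer with $\lfloor2^j\tau(y)\rfloor>\lfloor2^j\tau(I)\rfloor$. These sets partition $E_I$.

Fix $j$, and take as layers the maximal subtrees on which $\lfloor2^j\tau(I)\rfloor$ is constant. This number determines $\lfloor2^i\tau(I)\rfloor$ for $i\le j$. Hence $E_I^j=E_{R_\LL}^j\cap I$ for $I\in\LL$. The number of tops $R_\LL\subsetneq J$ containing a point $x$ is at most $1+2^j\sum_{I\subset J}h_I\chi_I(x)$. By (\ref{haz}), the system
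$${\boldsymbol\f}^j=(f\chi_{E_I^j}/G)_{I\in\T}$$
is therefore $(2^j+2)$-layered.

Next, $\mu(E_I^j)\le2^{1-j}\la|I|$. For $j=0$ this follows from (\ref{sat}). For $j\ge1$ and $y\in E_I^j$ we have $\tau(y)<\tau(I)+2^{1-j}$. So $J(y)$ belongs to the family ${\mathcal A}$ of those $J\subset I$ for which $\sum_{J\subset I'\subset I}h_{I'}<2^{1-j}$. Since $\sum_{J\in{\mathcal A}}h_J\chi_J\le2^{1-j}$ everywhere,
$$\mu(E_I^j)\le\la\sum_{J\in{\mathcal A}}h_J|J|\le2^{1-j}\la|I|.$$

By (\ref{dual}), $\|\f_I^j\|_{5,I}\le C2^{-3j/4}\la/\gamma$. As ${\bf f}=\sum_jG{\boldsymbol\f}^j$, Lemma \ref{prod} gives
$$\|V_\T{\bf f}\|_{L^5}\le C_L\la|R|^{1/5}\sum_{j\ge0}(j+1)2^{7j/10}2^{-3j/4},$$
and the series converges.
\end{proof}

Fix an interval $Q_0$ and $0<\ell_0\le|Q_0|$. Let $\T(R)$ denote the tree of all dyadic subintervals of $R$ of length at least $\ell_0$. By a \emph{pair} $(Q,E)$ we now mean an interval $Q\in\T(Q_0)$ and a set $E\subset Q$ with $\mu(E)>0$. Define
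$$D(Q,E)=\int_E\log\frac{100\,|f|\cp_Q(E)}{\mu(E)}\,d\mu.$$
By Jensen's inequality,
\begin{equation}\label{jen}
\int_E\log\frac{|f|\,|E|}{\mu(E)}\,d\mu\ge0.
\end{equation}
Together with (\ref{cap}), this shows that $0\le D(Q,E)<\infty$.

\begin{lemma}\label{step}
Let $(Q,E)$ be a pair and $\la=\mu(E)/|Q|$. There are at most countably many pairs $(Q_i,F_i)$, $i\ge1$, with $Q_i\subset Q$ and with disjoint sets $F_i\subset E$, such that the decreasing family
$$E_I=(E\cap I)\setminus\bigcup_{i:Q_i\supset I}F_i\quad(I\in\T(Q))$$
and the system ${\bf f}=(f\chi_{E_I})$ have the following properties:
\begin{enumerate}
\item for every $I$, either $\mu(E_I)=0$ or $\mu(E_I)\ge c\la|I|$;
\item $\|V_{\T(R)}{\bf f}\|_{L^5}\le C\la|R|^{1/5}$ for every $R\in\T(Q)$;
\item $\sum_iD(Q_i,F_i)\le D(Q,E)-\mu(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=\cp_Q(E)$. Choose $G=\sum_nc_ne_{n/|Q|}$ with $|G|\ge1$ on $E$ such that $\gamma=\|G\|_{5/4,Q}$ satisfies $\gamma^4|Q|\le2\kappa$. Let $A$ be a large absolute integer, to be fixed shortly, and let $L=A^{16}$.

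\emph{Step 1: thinning the spectrum of $G$.} In each $k$-block keep the $L$ indices with the largest $|c_n|$, preferring the smaller index in case of a tie. If $2^k\le L$, keep all of them. Let $\Gamma_k$ be the set of indices kept, and put
$$G_k=\sum_{n\in\Gamma_k}c_ne_{n/|Q|},\qquad\theta_k=\gamma^{-5/4}\sum_{n\notin\Gamma_k}|c_n|^{5/4}\in[0,1].$$
The sets $\Gamma_k$ decrease, so $\theta_k$ increases. Group the generations $k$ of $\T(Q)$ according to the value of $\lfloor A\theta_k\rfloor$. We obtain at most $A+1$ ranges of consecutive generations, which we call \emph{epochs}.

Let $[k',k'']$ be an epoch. If the $L$ largest terms are deleted from a sequence~$b$, the remaining terms are at most $L^{-4/5}\|b\|_{\ell^{5/4}}$ in modulus. Their $\ell^{4/3}$ norm is therefore at most $L^{-1/20}\|b\|_{\ell^{5/4}}$. This applies to $G-G_{k'}$ in each $k'$-block. Also, $\|G_{k'}-G_{k''}\|_{5/4,Q}\le A^{-4/5}\gamma$. Lemma \ref{scale} with $s=4$ gives
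$$\sum_{I\text{ of generation }k'}|I|\,\|G-G_{k''}\|_{5/4,I}^4\le CA^{-16/5}\gamma^4|Q|.$$
We fix $A$ so large that
\begin{equation}\label{ep}
\sum_{[k',k'']}\ \sum_{I\text{ of generation }k'}16\,|I|\,\|G-G_{k''}\|_{5/4,I}^4\le\frac{\gamma^4|Q|}{100}.
\end{equation}
For $k\le k''$, the series $G_{k''}$ has at most $L$ terms in each $k$-block. By Lemma~\ref{scale} with $s=\infty$, there is an absolute constant $C_1\ge1$ such that, for every $I$ in the epoch $[k',k'']$,
\begin{equation}\label{c1}
\cp_I(\{y\in I:|G_{k''}(y)|\ge1/2\})\le16\,|I|\,\|G_{k''}\|_{5/4,I}^4\le C_1\gamma^4|I|.
\end{equation}

\emph{Step 2: the construction.} We go down $\T(Q)$. Let $I$ be of generation $k$ in the epoch $[k',k'']$. Start with $E$ if $I=Q$, and otherwise with $E_{\widehat I}\cap I$, where $\widehat I$ is the parent of $I$. Apply the following operations to this set in turn.
\begin{itemize}
\item[(a)] If $k=k'$, remove the set of points where $|G_{k''}|<1/2$.
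\item[(b)] Remove a maximal family of disjoint subsets $F$ with $\mu(F)>0$ and
$$\mu(F)\ge100\,\la\gamma^{-4}\cp_I(F).$$
Such a family exists by Zorn's lemma and is at most countable.
\item[(c)] If the remaining set has $\mu$-measure less than $\la|I|/(32C_1)$, remove it.
\end{itemize}
What is left is $E_I$. Every removed set $F$ with $\mu(F)>0$ gives a pair $(I,F)$, and these are the pairs $(Q_i,F_i)$. Property (i) follows from (c).

By (a), $|G_{k''}|\ge1/2$ on $E_I$ throughout the epoch. By the maximality in (b), $\mu(F)\le100\,\la\gamma^{-4}\cp_I(F)$ for all $F\subset E_I$. In particular, (\ref{c1}) gives $\mu(E_I)\le100\,C_1\la|I|$. The intervals of $\T(R)$ in one epoch form trees with disjoint tops. Lemma \ref{ck} applies to each of them, with $G_{k''}$ in place of $G$, with $\ell=2^{-k''}|Q|$, and with $100\,C_1\la$ in place of $\la$. Adding the contributions of at most $A+1$ epochs proves (ii).

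\emph{Step 3: proof of {\rm(iii)}.} Put $\mu_i=\mu(F_i)$ and $\kappa_i=\cp_{Q_i}(F_i)$ for $i\ge1$. Also put $F_0=E\setminus\bigcup_{i\ge1}F_i$, $\mu_0=\mu(F_0)$ and $\kappa_0=|F_0|/100\le\kappa/100$. The index $0$ is omitted if $\mu_0=0$.

On a set removed in (a) we have $|G-G_{k''}|\ge1/2$. By (\ref{ep}), these sets have total capacity at most $\gamma^4|Q|/100$. The sets removed in (b) have total capacity at most $\gamma^4\mu(E)/(100\la)=\gamma^4|Q|/100$. Together with $\kappa_0$, all these capacities add up to at most $\kappa/20$.

The intervals at which a set of positive measure is removed in (c) are pairwise disjoint. So these sets have total $\mu$-measure at most $\mu(E)/(32C_1)$ and, by (\ref{c1}), total capacity at most $2C_1\kappa$. Applying the Cauchy--Schwarz inequality to the two groups separately, we get
$$\sum_{i\ge0}\Big(\frac{\mu_i\kappa_i}{\mu(E)\kappa}\Big)^{1/2}\le\frac1{\sqrt{20}}+\frac14\le\frac12.$$
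By (\ref{jen}), $\int_{F_0}\log(100|f|\kappa_0/\mu_0)\,d\mu\ge0$. Adding this term and using the concavity of the logarithm, we obtain
\begin{align*}
\sum_{i\ge1}D(Q_i,F_i)-D(Q,E)&\le\sum_{i\ge0}\mu_i\log\frac{\kappa_i\,\mu(E)}{\mu_i\,\kappa}\\
&\le2\mu(E)\log\sum_{i\ge0}\Big(\frac{\mu_i\kappa_i}{\mu(E)\kappa}\Big)^{1/2}\le-\mu(E).\qedhere
\end{align*}
\end{proof}

Iterating Lemma \ref{step} gives the decomposition on which both theorems rest.

\begin{theorem}\label{dec}
There are at most countably many intervals $Q_u\in\T(Q_0)$ (repetitions are allowed), numbers $\la_u>0$ and decreasing families $(E_I^u)_{I\in\T(Q_u)}$ such that, with ${\bf f}^u=(f\chi_{E_I^u})$,
\begin{enumerate}
\item for each $I\in\T(Q_0)$, the sets $E_I^u$ with $Q_u\supset I$ partition $I$ up to a set of $\mu$-measure zero;
\item either $\mu(E_I^u)=0$ or $\mu(E_I^u)\ge c\la_u|I|$;
\item $\|V_{\T(R)}{\bf f}^u\|_{L^5}\le C\la_u|R|^{1/5}$ for every $R\in\T(Q_u)$;
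\item $\sum_u\la_u|Q_u|\le C\int_{Q_0}Mf$.
\end{enumerate}
The constants do not depend on $f$, $Q_0$ or $\ell_0$.
\end{theorem}

\begin{proof}
We may assume that $\mu(Q_0)>0$. Apply Lemma \ref{step} to $(Q_0,Q_0)$, then to each of the resulting pairs, and so on. Let $(Q_u,E^u)$ be all the pairs that occur, including the first, and let $\la_u=\mu(E^u)/|Q_u|$. Properties (ii) and (iii) are given by the lemma. Since $D\ge0$, part (iii) of the lemma telescopes to
$$\sum_u\mu(E^u)\le D(Q_0,Q_0)=\int_{Q_0}|f|\log\frac{100\,|f|}{\av{|f|}_{Q_0}}.$$
By (\ref{stein}), this proves (iv).

After $n$ rounds, $I$ is partitioned into the sets $E_I^u$ of the pairs already treated and the sets $E^u\cap I$ of the pairs produced in the last round, where in both cases $Q_u\supset I$. The total $\mu$-measure of the latter sets tends to zero, because $\sum_u\mu(E^u)<\infty$. This proves (i).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{wt}}
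Take compactly supported simple functions $f_n$ with $f_n\to f$ and $|f_n|\le|f|$. Then $\Car f\le\liminf\Car f_n$ by dominated convergence. So we may assume that $f$ is a non-zero compactly supported simple function. By Lemma \ref{red}, it suffices to estimate $V_\T f$ for an arbitrary tree $\T$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\T'$ be any tree, with top $R$. Apply Theorem \ref{dec} with $Q_0=R$ and with $\ell_0$ so small that $\T'\subset\T(R)$. By (i), $V_{\T'}f\le\sum_uV_{\T(Q_u)}{\bf f}^u$. By (iii), H\"older's inequality and (iv),
\begin{equation}\label{loc}
\int_RV_{\T'}f\le C\sum_u\la_u|Q_u|\le C\int_RMf.
\end{equation}

Now split $\T$ into trees $\T_R$ with tops $R$ by stopping at $\av g_I>2\av g_R$. Then $\sum_R\av g_R\chi_R\le2Mg$. On each half of a leaf of $\T_R$, the function $V_{\T_R}f$ is constant and the average of $g$ is at most $8\av g_R$. Therefore, by (\ref{loc}),
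$$\int(V_\T f)g\le8\sum_R\av g_R\int_RV_{\T_R}f\le C\int Mf\,Mg.$$
This proves (\ref{bil}). The upper bound for $\|\Car\|_{L^p\to L^p}$ follows by duality, since $\|M\|_{L^p\to L^p}\le Cp'$ and $pp'\le2\max(p,p')$. The lower bound was explained in the Introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{llogl}]
Regard $f$ as a $1$-periodic function, and let $f_0=f\chi_{[-1,2]}$. The function $\frac1{\sin\pi y}-\frac1{\pi y}$ is bounded for $|y|\le1/2$. Comparing the Dirichlet kernel with the kernel of $S_{[-n-1/2,n+1/2]}$, we get $S^*f\le\Car f_0+C\|f\|_{L^1({\mathbb T})}$ on $[0,1]$. By (\ref{bil}) with $g=\chi_{[0,1]}$,
$$\int_0^1\Car f_0\le C\int_\R\frac{Mf_0(x)}{1+|x|}\,dx\le C\|f\|_{L\log L({\mathbb T})}.$$
Almost everywhere convergence follows because trigonometric polynomials are dense in $L\log L({\mathbb T})$.
\end{proof}

For Theorem \ref{wt} we first show that the maximally modulated square function satisfies a linear $A_2$ bound.

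\begin{lemma}\label{sq}
For every tree $\T$ and every $w\in A_2$,
$$\|\Sq_\T f\|_{L^2(w)}\le C[w]_{A_2}\|f\|_{L^2(w)}.$$
\end{lemma}

\begin{proof}
Let $\sigma=w^{-1}$ and $\alpha_I=\av{|f|}_I/\av\sigma_I$. Split $\T$ into trees $\T_P$ with tops $P$ by stopping at $\alpha_I>2\alpha_P$. Then $\sum_P\alpha_P\chi_P\le2M_\sigma(fw)$, where $M_\sigma$ is the dyadic maximal operator with respect to $\sigma$.

Fix $P$. Split $\T_P$ further into trees $\T'$ with tops $R$, by stopping when $\av{|f|}_I>4\av{|f|}_R$ or $\av w_I>4\av w_R$. The new tops inside $R$ cover at most half of~$R$. Hence
\begin{equation}\label{sp}
\sum_R\mu(R)\le2\int_PMf.
\end{equation}
Apply Theorem \ref{dec} with $Q_0=P$ and $\ell_0$ small. By (i) and (ii), the sum of $\la_u$ over all $u$ with $Q_u\supset I$ and $\mu(E_I^u)>0$ is at most $C\av{|f|}_I$. So, for $I\in\T'$,
$$|d_I(f,\xi)|^2\le C\av{|f|}_R\sum_{u:Q_u\supset I}\la_u^{-1}|d_I(f\chi_{E_I^u},\xi)|^2.$$
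An index $u$ contributes only if $Q_u\in\T'$, or if $Q_u\supsetneq R$ and $\mu(E_R^u)>0$. We use (iii) on $Q_u$ in the first case, and (iii) and (ii) on $R$ in the second. This gives
$$\int(\Sq_{\T'}f)^2\le C\av{|f|}_R\Big(\sum_{u:Q_u\in\T'}\la_u|Q_u|+\mu(R)\Big).$$
On each leaf of $\T'$, the function $\Sq_{\T'}f$ is constant and the average of $w$ is at most $8\av w_R$. Also, $\av w_R\av{|f|}_R\le2\alpha_P[w]_{A_2}$. Summing over $\T'$ and using (iv) and (\ref{sp}), we find
$$\int(\Sq_{\T_P}f)^2w\le C[w]_{A_2}\,\alpha_P\int_PMf.$$
Finally we sum over $P$ and apply Buckley's bound:
\begin{align*}
\int(\Sq_\T f)^2w&\le C[w]_{A_2}\|M_\sigma(fw)\|_{L^2(\sigma)}\|Mf\|_{L^2(w)}\\
&\le C[w]_{A_2}^2\|f\|_{L^2(w)}^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{wt}]
By Theorem \ref{ext}, it suffices to treat $p=2$. Let $N=[w]_{A_2}$, let $\e=c/N$ with $c$ small, and put $p_\pm=2/(1\mp\e)$. Set $Uh=\Sq_\T h+Mh$. By Lemma \ref{sq}, Buckley's bound, Theorem \ref{ext} and (\ref{open}), for compactly supported simple $h$,
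\begin{equation}\label{ppm}
\int(Uh)^{p_\pm}w\le CN^{2+C/N}\int|h|^{p_\pm}w\le CN^2\int|h|^{p_\pm}w.
\end{equation}

For $j\in\Z$ let $t_j=2^{jN}$ and $f_j=f\chi_{\{t_{j-1}<|f|\le t_j\}}$. Only finitely many $f_j$ are non-zero. Define
$$g=\max_{j,\pm}\ t_j\,(Uf_j/t_j)^{p_\pm/2}.$$
Where $f_j\ne0$, we have $(|f_j|/t_j)^{p_\pm-2}\le C$. Hence (\ref{ppm}) gives
\begin{equation}\label{g}
\int g^2w\le CN^2\sum_{j,\pm}t_j^{2-p_\pm}\int|f_j|^{p_\pm}w\le CN^2\int|f|^2w.
\end{equation}

We check the hypothesis of Lemma \ref{sum} with $r=2$, $v=w$ and $A=C\sqrt N$. Let $\T'\subset\T$ be a tree with top $R'$ such that $\inf_Ig\le\la$ for all $I\in\T'$. Put
$$s_j=|jN-\log_2\la|,\qquad\la_j=2^{-\e s_j}\la.$$
By the definition of $g$, $\inf_IUf_j\le\la_j$ for $I\in\T'$. It follows that $\av{|f_j|}_I\le\la_j$ and $\sum_{I'\in\T:I'\supset I}|d_{I'}(f_j,\xi)|^2\le\la_j^2$ for all $I\in\T'$ and all $\xi$. In particular, $\Sq_{\T'}f_j\le\la_j$.

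Thus Lemma \ref{chain}(ii) applies to $f_j/(2\la_j)$ on $\T'$. We take this function itself as~$h$. Since $|f_j|/\la_j\le4^{s_j}$, we may take $B=16^{s_j}$, and $N+3s_j$ as the parameter $N$ of that lemma. By (\ref{ainf}),
$$\|V_{\T'}f_j\|_{L^4(w)}\le C\la\,2^{-cs_j/N}\sqrt{N+s_j}\ w(R')^{1/4}.$$
Each interval $[iN,(i+1)N)$ contains $s_j$ for at most two values of $j$. Summing over $j$, we obtain $\|V_{\T'}f\|_{L^4(w)}\le C\sqrt N\la\,w(R')^{1/4}$. Lemma \ref{sum} and (\ref{g}) now give
$$\|V_\T f\|_{L^2(w)}\le CN^{3/2}\|f\|_{L^2(w)},$$
as required.
\end{proof}

\section{Concluding remarks}
\subsection{On the sharp weighted exponent}
Let $\gamma_p$ be the infimum of the exponents $\gamma$ for which $\|\Car\|_{L^p(w)\to L^p(w)}\le C_{p,\gamma}[w]_{A_p}^\gamma$. Comparison with $H$ and Theorem \ref{wt} give
$$\max\Big(1,\frac1{p-1}\Big)\le\gamma_p\le\frac32\max\Big(1,\frac1{p-1}\Big).$$
By Theorem \ref{main}, the unweighted norms of $\Car$ and $H$ have the same order at both endpoints. So the method of \cite{LPR} cannot raise the lower bound. This and Lemma \ref{sq} suggest the following.

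\begin{con}
For all $w\in A_2$, $\|\Car\|_{L^2(w)\to L^2(w)}\le C[w]_{A_2}$.
\end{con}

\subsection{Sparse bounds and larger spaces}
For the Hilbert transform, (\ref{bil}) follows from a sparse bound with $L^1$ averages of both functions. The Carleson operator has no such bound, since by Kolmogorov's example it is not of weak type $(1,1)$. Theorem \ref{dec} serves as a substitute. The function $\sum_u\la_u\chi_{Q_u}$ satisfies the same $L^1$ estimate as a sparse operator applied to $|f|$, although the intervals $Q_u$ need not form a sparse family.

Corollary \ref{llogl} does not identify the largest Orlicz space in which Fourier series converge almost everywhere. Our argument gives no information on the range between $L\log L$ and the classes in Konyagin's theorem.

\end{document}
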